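\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\le{\leqslant}\def\ge{\geqslant}\def\eps{\varepsilon}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\F{\mathbb F}
\def\E{\mathbb E}\def\P{\mathbb P}\def\Nm{\mathrm N}
\def\cP{\mathcal P}\def\cO{\mathcal O}\def\cU{\mathcal U}\def\cK{\mathcal K}
\def\cH{\mathcal H}\def\cZ{\mathcal Z}\def\cB{\mathcal B}\def\cR{\mathcal R}
\def\cW{\mathcal W}\def\cV{\mathcal V}\def\cY{\mathcal Y}
\def\bx{\mathbf x}\def\be{\mathbf e}\def\by{\mathbf y}\def\bw{\mathbf w}
\def\fd{\mathfrak d}\def\fS{\mathfrak S}\def\d{\,\mathrm d}

\begin{document}
\title{Arithmetic Ramsey theory in four prime variables}
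\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chapman and Chow characterised the equations $a_1h(x_1)+\cdots+a_sh(x_s)=b$ that are partition or density regular over the primes. When $h$ is quadratic they need $s\ge5$. We treat four variables, where the circle method does not apply. We prove Rado's criterion for four squares of shifted primes, so every finite colouring of the numbers $p-1$ contains a monochromatic Pythagorean quadruple. We also show that the equation is partition regular over the primes, for every quadratic $h$, whenever $b$ and the sum of the coefficients vanish. Under these conditions it is density regular over the primes if and only if $h'(0)\ne0$ or $a_1a_2a_3a_4$ is a square. This completes the classification of density regularity over the primes in degree two, and shows that five variables is the exact threshold for the Chapman--Chow density criterion. The main ingredient is a transference theorem for arbitrary dense sets of primes on a quaternary quadratic cone.
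\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Rado \cite{Rad} proved that a homogeneous linear equation has a monochromatic solution in every finite colouring of the positive integers precisely when some non-empty set of its coefficients sums to zero. When all of the coefficients sum to zero and there are at least three variables, Roth's method finds non-constant solutions in any set of positive upper density. Both facts have analogues in the set $\cP$ of primes. Green \cite{Gre} established the density statement, and L\^e \cite{Le} showed that Rado's criterion governs colourings of $\cP-1$ and of $\cP+1$.

For diagonal quadratic equations in at least five variables, the analogue of Roth's theorem is due to Browning and Prendiville \cite{BP}, and that of Rado's criterion to Chow, Lindqvist and Prendiville \cite{CLP}. Chow \cite{Cho} extended the former result to the primes. The general equation
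\begin{equation}\label{main}
a_1h(x_1)+\cdots+a_sh(x_s)=b,
\end{equation}
where $h\in\Z[x]$, $b\in\Z$ and the $a_i$ are non-zero integers, was studied over the primes by Chapman and Chow \cite{CC}. Following them, call \eqref{main} \emph{partition regular over the primes} if it has a monochromatic non-constant solution in every finite colouring of $\cP$. Call it \emph{density regular over the primes} if it has a non-constant solution in every subset of $\cP$ of positive relative upper density. A polynomial is \emph{intersective of the second kind} if it has a root coprime to $n$ modulo every $n$. They showed that if $s\ge s_0(\deg h)$, then these two properties are equivalent to the following two conditions respectively.
\begin{enumerate}
\item[(P)] There is a non-empty set $I$ with $\sum_{i\in I}a_i=0$, and $b=(a_1+\cdots+a_s)m$ for an integer $m$ such that $h-m$ is intersective of the second kind.
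\item[(D)] We have $b=a_1+\cdots+a_s=0$.
\end{enumerate}

Here $s_0(2)=5$. All of these quadratic results rest on restriction estimates with exponent greater than four, and in four variables the minor arcs are at least as large in absolute value as the main term. Even without a colouring, the representation of large $N\equiv4\pmod{24}$ by four squares of primes was established only very recently; see Green and Peluse \cite{GP}, who also report a simultaneous proof by Ding, Li, Liu, Sun and Zhao. The argument in \cite{GP} uses very strong Gowers uniformity of the von Mangoldt function, which a colour class need not share.

Our main result treats four variables. The answer differs from the one in five.

\begin{thm}\label{thm1}
Let $h$ be an integer polynomial of degree two, let $s=4$, and put $\Delta=a_1a_2a_3a_4$.
\begin{enumerate}
\item[(PR)] Suppose that $(a_1+\cdots+a_4)h-b$ has no simple root. Then \eqref{main} is partition regular over the primes if and only if \textup{(P)} holds.
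\item[(DR)] Equation \eqref{main} is density regular over the primes if and only if \textup{(D)} holds and either $h'(0)\ne0$ or $\Delta$ is a square.
\end{enumerate}
\end{thm}

The hypothesis in (PR) holds for every $h$ under condition (D). It also holds when $b=0$ and $h(x)=(x\pm1)^2$, which gives Rado's criterion.

\begin{cor}
The equation $a_1x_1^2+\cdots+a_4x_4^2=0$ has a monochromatic solution in distinct elements of $\cP-1$, for every finite colouring, if and only if some non-empty set of its coefficients sums to zero. The same holds for $\cP+1$. In particular, both sets contain monochromatic solutions to $x^2+y^2+z^2=w^2$.
\end{cor}

\begin{remark}
The equation $p_1^2+p_2^2+p_3^2=3p_4^2$ satisfies (D). It is partition regular over the primes but not density regular over them, so the value $s_0(2)=5$ cannot be lowered. No quadratic equation \eqref{main} with $s\le3$ is density regular over the primes (Lemma \ref{three}). Together with \cite{CC}, Theorem \ref{thm1} therefore decides density regularity over the primes in degree two for every $s$.
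\end{remark}

The obstruction comes from quadratic reciprocity, and our second theorem shows that it affects only the inert primes. Let $\cP^\circ$ be the set of primes that split in $\Q(\sqrt\Delta)$ if $h'(0)=0$ and $\Delta$ is not a square, and let $\cP^\circ=\cP$ otherwise. Write $\cP_N$ for the set of primes up to $N$.

\begin{thm}\label{thm2}
Let $h$ have degree two, let $s=4$, and let $\eps,\delta>0$ and $r\ge1$. Let $N$ be sufficiently large in terms of these data and the equation.
\begin{enumerate}
\item[(PR)] Suppose that \textup{(P)} holds and $(a_1+\cdots+a_4)h-b$ has no simple root. Then every $r$-colouring of $\cP_N$ has at least $N^{2-\eps}$ monochromatic solutions to \eqref{main} in distinct primes.
\item[(DR)] Suppose that \textup{(D)} holds. Then every $A\subseteq\cP_N$ with $|A\cap\cP^\circ|\ge\delta|\cP_N|$ contains at least $N^{2-\eps}$ solutions to \eqref{main} in distinct primes.
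\end{enumerate}
\end{thm}

\begin{remark}
We do not settle partition regularity when $a_1+\cdots+a_4\ne0$ and $h-m$ has two distinct roots. In that case the quadric is not a cone, and our parametrisation is unavailable. Nor do we obtain the expected order $N^2/(\log N)^4$ for the number of solutions.
\end{remark}

\subsection*{Methods}
After completing the square, the equation says that two binary norm forms take proportional values. From \cite{GP} we take the idea of forcing these values to have a divisor $D$ with many prime factors. Each solution then has many rotations, and Cauchy--Schwarz leads to averages of four linear forms.

The bound obtained in \cite{GP} loses powers of $D$ and of $\log N$. For arbitrary sets we can afford no loss at all, and we remove it in three steps.
\begin{enumerate}[(i)]
\item We parametrise the cone by a biquadratic algebra and use only elements of almost prime norm. This allows Cauchy--Schwarz to be applied relative to sieve majorants, in the manner of Green and Tao \cite{GT10}.
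\item The resulting Gowers norms live on progressions of very large modulus. We choose $D$ at random and apply the concatenation theorem of Tao and Ziegler \cite{TZ}. It follows that only global nilsequences affect the count.
\item We show that the cone detects only congruences, size, and the phases $e(\theta x^2)$.
\end{enumerate}
What remains is an integral over a compact space with real, $p$-adic and combinatorial factors, a point of view advocated by Chow, Prendiville and Vazquez \cite{CPV}. Reciprocity determines which local solutions we can reach. We cannot use the $W$-trick to select a single residue class, since the rotations must mix the classes. We therefore keep all of them in the model.

\subsection*{Organisation}
In \S\ref{s2} we collect standard tools, prove the necessary conditions, and parametrise the cone. In \S\ref{s3} we state the transference theorem, Theorem \ref{transfer}, and deduce our main results. After a sieve estimate in \S\ref{s4}, we construct a weighted count in \S\ref{s5} and reduce Theorem \ref{transfer} to two propositions. These are proved in \S\ref{s6} and \S\ref{s7}.

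\subsection*{Notation}
We write $[N]=\{1,\ldots,N\}$ and $e(x)=e^{2\pi ix}$, and $(\cdot,\cdot)_v$ is the Hilbert symbol. The equation is fixed throughout. We let $N\to\infty$ through a sequence and take limits along a non-principal ultrafilter. The symbols $\lim$, $o$, $O$ and $\ll$ refer to this limit, and objects may depend on $N$ unless they are called fixed. A statement proved for every sequence of parameters thus holds uniformly in those parameters. A sequence of finite measure spaces of bounded mass has a limiting Loeb measure, and every bounded measurable function agrees almost everywhere with the limit of a bounded sequence of functions.

A \emph{nilsequence} is a function $n\mapsto F(g(n)\Gamma)$, where the filtered nilmanifold $G/\Gamma$ and the Lipschitz function $F$ are fixed, and the polynomial sequence $g$ may depend on $N$. The degree is at most four unless stated otherwise. Two functions are \emph{orthogonal} if the mean of their product is $o(1)$. For $f:[X]\to\R$, we define $\|f\|_{U^d(q)}^{2^d}$ to be the average of $\|f(q\,\cdot\,+b)\|_{U^d[X/q]}^{2^d}$ over the classes $b$ modulo $q$. Unless it is said to be fixed, $w$ tends to infinity sufficiently slowly with $N$. We put $W=\prod_{p\le w}p$.

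\section{Preliminaries}\label{s2}

\subsection{Useful ingredients}
We use the following results, for functions on $[X]$ with $X\to\infty$.

\begin{enumerate}
\item[(A)] \emph{The inverse theorem} \cite{GTZ} \emph{and its converse} \cite[\S11]{GT10}. A bounded function orthogonal to all nilsequences has $U^5$ norm $o(1)$. If $\E|f|\ll1$ and $\|f\|_{U^{d+1}}=o(1)$, then $f$ is orthogonal to all nilsequences of degree $d$.

\item[(B)] \emph{The relative inverse theorem} \cite[Theorem 5.1]{DK}; compare \cite[Proposition 10.1]{GT10}. Suppose that $\nu\ge0$, $\|\nu-1\|_{U^6}=o(1)$, $|f|\ll1+\nu$ and $\|f\|_{U^3}\ge\gamma$. Then $\E f\psi\gg_\gamma1$ for a real $1$-bounded nilsequence $\psi$ of degree two and complexity $O_\gamma(1)$.

\item[(C)] \emph{Concatenation.} For each $\gamma>0$ there are $J$ and $\eps>0$ with the following property. If $|f|\le2$ and $\|f\|_{U^5}\le\eps$, then there do not exist $J$ pairwise coprime integers $q\le X^{1/10}$ with $\|f\|_{U^3(q)}\ge\gamma$. This is the qualitative Bessel inequality \cite[Theorem 1.23]{TZ}, applied to the progressions $q\Z\cap[-X,X]$. For coprime moduli, the sum of two such progressions is a smoothly weighted interval.

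\item[(E)] \emph{Equidistribution} \cite[Theorems 8.6 and 10.2]{GT12}. Consider a box whose side lengths tend to infinity. Call a real polynomial \emph{major} if it is the sum of a polynomial bounded on the box and a rational polynomial with bounded denominator. Call a polynomial sequence $g$ in $G$ \emph{totally equidistributed} if it equidistributes in $G/\Gamma$ on each fixed residue class in each sub-box of positive relative volume. This holds if and only if $\varpi\circ g$ is major for no non-trivial horizontal character $\varpi$. Every $g$ factorises as $g_1g'g_2$. Here $g_1$ is a bounded Lipschitz function of the rescaled variables, $g_2$ is rational and periodic modulo $\Gamma$ with bounded period, and $g'$ is totally equidistributed for a fixed connected rational subgroup $G'$.
\end{enumerate}

\subsection{Completing the square}
Write $h(x)=c(c_1x+c_0)^2+c'$, where $c,c'\in\Q$ and $c_1>0$, $c_0$ are coprime integers. Then $c_0=0$ if and only if $h'(0)=0$. If a quadratic with a double root is intersective of the second kind, then the root is a unit at every prime, so it is $\pm1$. Under either hypothesis of Theorem \ref{thm2}, our equation therefore becomes
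\begin{equation}\label{cone}
Q(\bx):=a_1x_1^2+\cdots+a_4x_4^2=0,\qquad x_i\in c_1\cP+c_0.
\end{equation}
We have $\sum_{i\in I}a_i=0$, where either $I=[4]$, or else $|I|\in\{2,3\}$ and $(c_1,c_0)=(1,\pm1)$.

\subsection{Necessary conditions}
Conditions (P) and (D) are necessary for every $s$, by \cite[Corollary 2.4]{CC}. Theorem \ref{thm1} thus follows from Theorem \ref{thm2} and the next lemma. The underlying obstruction for primitive points on quaternary cones is known; see Lindqvist \cite{Lin} and Bright and Kok \cite{BK}.

\begin{lemma}
Suppose that $a_1+\cdots+a_4=0$ and $\Delta$ is not a square. Then there is a modulus $q$ with the following property. If $\bx$ is a non-constant zero of $Q$ in primes lying in a single reduced class modulo $q$, then $(\frac{\Delta}{x_1})=1$.
\end{lemma}

\begin{proof}
Extend the isotropic vector $\mathbf 1=(1,1,1,1)$ to a hyperbolic pair. This gives rational linear coordinates $t,t',y_1,y_2$, in which $\mathbf 1$ is $(1,0,0,0)$ and
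\[
Q=2tt'+c(y_1^2-\Delta y_2^2),\qquad c\in\Q^\times.
\]
Let $S$ consist of $\infty$ and the primes at which $2$, $c$, $\Delta$ or the change of coordinates is not invertible. Let $q$ be a high power of the product of these primes. Then $t=t(\bx)$ is non-zero, and $t/x_1$ is a square in $\Q_p$ for each prime $p\in S$.

Suppose that $p\notin S$ is inert and divides $t$. Then $p$ divides $y_1$ and $y_2$. Since $\bx$ is primitive, $p\nmid t'$, so $t$ has even valuation at $p$. Hence $(t,\Delta)_p=1$ for all $p\notin S$. If $\Delta<0$, then $Q$ is Lorentzian and the positive vectors $\bx$ and $\mathbf 1$ lie on the same half of the cone, so $t>0$. Two applications of Hilbert reciprocity now give
\[
1=\prod_{v\in S}(t,\Delta)_v=\prod_{v\in S}(x_1,\Delta)_v=\Big(\frac{\Delta}{x_1}\Big).\qedhere
\]
\end{proof}

\begin{lemma}\label{three}
If $\deg h=2$ and $s\le3$, then \eqref{main} is not density regular over the primes.
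\end{lemma}

\begin{proof}
We may assume (D). If $s=2$, there are finitely many non-constant solutions in primes. Let $s=3$, complete the square, and discard the prime $-c_0/c_1$ if there is one. A non-constant solution has distinct coordinates. The integer zeros of size $O(N)$ have the form $m\,\mathbf q(\by)$, where $\mathbf q$ is a fixed triple of rational binary quadratic forms, $m\in\Z$, $\by\in\Z^2$ and $|m||\by|^2\ll N$. When $c_0=0$, only bounded $m$ give primes.

The solutions involving a prime below $N^{1/2}$ number $N^{1/2+o(1)}$. For the others, apply an upper bound sieve to the three primality conditions, sieving in $m$ if $|\by|\le N^{1/4}$ and in $\by$ otherwise. This gives $O(N(\log\log N)^{O(1)}/(\log N)^2)$ non-constant solutions in $\cP_N$. Deleting the largest prime from each non-constant solution therefore leaves a set of relative density one.
\end{proof}

\subsection{Parametrising the cone}
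Since $I$ indexes coefficients of both signs, we may relabel and negate so that $1\in I$ and $a_1,a_2>0$. Put
\[
d_1=-a_1a_2,\quad d_2=-a_3a_4,\quad K_j=\Q[T]/(T^2-d_j),\quad L=K_1\otimes K_2,
\]
and let $\cO=\Z[\sqrt{d_1},\sqrt{d_2}]\subset L$. Then $K_1$ is an imaginary quadratic field. Hence $L$ is a product of $n$ fields $L_i$, where either $n=1$, or $n=2$ and $L\cong K_1\times K_1$. In $L$ and in $K_j$, we write $\Nm$ for the norm to $\Q$ and $\Nm_i$ for the norm of the $i$th component.

Let $\sigma_j$ be the involution of $L$ that fixes $K_j$ and conjugates the other tensor factor, and set $u_j(z)=z\,\sigma_jz\in K_j$. Then $\Nm u_j(z)=\Nm z$. Replacing $z$ by $\sigma_1z$ fixes $u_1$ and conjugates $u_2$, and symmetrically for $\sigma_2$. The algebra fixed by $\sigma_1\sigma_2$ is $E\cong\Q[T]/(T^2-\Delta)$, and on $E$ both $u_j$ equal the norm from $E$ to $\Q$.

Identify $(x_1,x_2)$ with $v_1=a_1x_1+x_2\sqrt{d_1}$, and $(x_3,x_4)$ with $v_2=a_3x_3+x_4\sqrt{d_2}$. Then $Q=\Nm v_1/a_1+\Nm v_2/a_3$. The rule
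\[
z\cdot(v_1,v_2)=(u_1(z)v_1,\,u_2(z)v_2)
\]
therefore defines an action of the torus $L^\times$ on the variety
\[
H=\{\bx:Q(\bx)=0,\ a_1x_1^2+a_2x_2^2\ne0\}.
\]
The indicator vector $\be$ of $I$ lies in $H$. Over an algebraic closure, $(u_1,u_2)$ is the map
\[
(z_{00},z_{01},z_{10},z_{11})\mapsto(z_{00}z_{01},z_{10}z_{11};\,z_{00}z_{10},z_{01}z_{11}).
\]
Thus the action is transitive, with a one-dimensional torus as stabiliser. In particular, $z\mapsto z\cdot\be$ is a submersion over every local field.

Henceforth $S$ consists of $\infty$ and the primes up to a large fixed number $w_0$. We require that $S$ contain the prime divisors of $2c_1\Delta(a_1e_1+a_2e_2)$, and those of $c_0$ if $c_0\ne0$. If $E$ is a field, we also require that the primes above $S$ generate its class group. By Lang's theorem and Hensel's lemma, for $p\notin S$ the map $z\mapsto z\cdot\be$ sends Haar measure on $(\cO\otimes\Z_p)^\times$ to the uniform measure on $H(\Z_p)$.

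Put $\Q_S=\prod_{v\in S}\Q_v$, and define the open set
\[
\cH_S=\{m\,z\cdot\be:\ m\in\Q^\times\text{ is an $S$-unit},\ z\in(L\otimes\Q_S)^\times\}\subseteq H(\Q_S).
\]
For $t\in\Q_S^\times$, let $\chi_S(t)=\prod_{v\in S}(t_v,\Delta)_v$.

\begin{lemma}\label{access}
If $\chi_S(t)=1$, then $t\be\in\cH_S$.
\end{lemma}

\begin{proof}
If $E$ is split, then $t$ is a norm from $E\otimes\Q_S$. Otherwise, extend $t$ by ones to an id\`ele. By class field theory, it is a rational number $m$ times the norm of an id\`ele $z$ of $E$. After multiplying $z$ by an element of $E^\times$ and adjusting $m$, we may assume that $z$ is a unit outside $S$. Then $m$ is an $S$-unit.
\end{proof}

\section{The compact model}\label{s3}

\subsection{The primes}
Let $\Lambda$ be $c_1\log N$ times the indicator function of $(c_1\cP+c_0)\cap(\sqrt N,N]$, and let $\mathsf P$ be the Loeb probability measure given by the weights $\Lambda/N$. Let $\cU_\infty=(0,1)$ and $\cU_p=c_1\Z_p^\times+c_0$, with uniform probability measures $\mu_v$. Write $\Lambda^{(p)}$ for the density of $\mu_p$ on $\Z_p$, and put
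\[
\Lambda_w=\prod_{p\le w}\Lambda^{(p)},\qquad W_0=c_1W.
\]
The function $\Lambda_w$ has period $W_0$. By the asymptotic formula for linear equations in primes \cite{GT10,GT12b,GTZ},
\begin{equation}\label{primes}
\big\|\tfrac{\varphi(W)}W(\Lambda-\Lambda_w)(M\,\cdot\,+b)\big\|_{U^5[N/M]}=o(1)
\end{equation}
for all $b\in[M]$, whenever $M=M(w)$ is a $w$-smooth multiple of $W_0$.

Consider the group of sequences $\theta=\theta_N\in\R/\Z$, modulo the ultrafilter. Those for which $\theta x^2$ is major on $[N]$ form a divisible subgroup containing all the torsion. Choose a complement $\Theta$. It is a vector space over $\Q$, so multiplication by a non-zero integer is an automorphism of its compact dual $\cK$. We use Baire sets on $\cK$. Let $\kappa(x)\in\cK$ be the character $\theta\mapsto\lim e(\theta x^2)$, and define
\[
\iota(x)=\big(\lim x/N,\ (\lim x)_p,\ \kappa(x)\big).
\]
Continuous functions of $\iota$ are uniform limits of nilsequences. By \eqref{primes}, (A) and (E), the map $\iota$ sends $\mathsf P$ to the product probability measure on $\prod_v\cU_v\times\cK$. For a bounded function $g$, let $\phi_g$ be the function on this space given by the conditional expectation of $g$ with respect to $\iota$. For a set $A$, write $\phi_A=\phi_{1_A}$.

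\subsection{The solutions}
For $p\notin S$, let $\lambda_p$ be the uniform measure on $H(\Z_p)$ conditioned on $\cU_p^4$. A subscript $S$ denotes a product over the places in $S$, and a superscript $S$ denotes a product over the other places.

\begin{lemma}\label{local}
The mean of $\prod_i\Lambda^{(p)}(x_i)$ over $H(\Z_p)$ is $1+O(p^{-2})$. The marginals of $\lambda^S$ are absolutely continuous with respect to $\mu^S$. If $i\ne j$ and $F,F':\cU^S\to[0,1]$ are measurable, then
\[
\int F(x_i)F'(x_j)\d\lambda^S=\int F\d\mu^S\int F'\d\mu^S+O(w_0^{-1/2}).
\]
\end{lemma}

\begin{proof}
The set $H(\F_p)$ has $p^3+O(p^2)$ points. Of these, $p^2+O(p)$ have $x_i=c_0$, and $O(p)$ have $x_i=x_j=c_0$. This gives the first assertion.

Condition each $\lambda_p$ further on the event that $p$ divides at most one coordinate. This changes $\lambda^S$ by $O(1/w_0)$ in total variation. Given $(x_i,x_j)$, the other two coordinates now form a non-singular point of a conic. There are at most $2p$ choices for it modulo $p$, and there are $p+O(1)$ choices unless $p\mid a_ix_i^2+a_jx_j^2$. So the density of $(x_i,x_j)$ with respect to $\mu_p\times\mu_p$ is $O(1)$, and it is $1+O(1/p)$ outside a set whose rows and columns have measure $O(1/p)$.

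Each marginal thus has density $1+O(1/p)$, and the product of these densities over $p\notin S$ is within $O(w_0^{-1/2})$ of $1$ in $L^2$. By Schur's test, the maximal correlation between $x_i$ and $x_j$ at $p$ is $O(1/p)$. The maximal correlation of a product is the supremum over its factors \cite{Wit}. The displayed estimate follows. Applying it with larger $w_0$ to the sections of a null set gives absolute continuity.
\end{proof}

Let $\lambda_{\cK}$ be Haar measure on $\{\boldsymbol\kappa\in\cK^4:\sum a_i\kappa_i=0\}$. Let $\lambda_S$ be any measure with a positive smooth density on $\cH_S\cap\cU_S^4$.

\begin{thm}[Transference]\label{transfer}
Let $A=A_N\subseteq(c_1\cP+c_0)\cap[N]$, and suppose that
\begin{equation}\label{positive}
\int\phi_A^{\otimes4}\d(\lambda_S\times\lambda^S\times\lambda_{\cK})>0.
\end{equation}
Then, for each fixed $\eps>0$, the set $A$ contains at least $N^{2-\eps}$ solutions to \eqref{cone} with distinct coordinates.
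\end{thm}

\begin{proof}[Proof of Theorem \ref{thm2} given Theorem \ref{transfer}]
Take a sequence of counterexamples, apply the map $p\mapsto c_1p+c_0$, and rename $N$. It suffices to verify \eqref{positive}, for some $S$, for the given set or for one of the colour classes.

As $w_0\to\infty$, the indicator function of $\{\chi_S=1\}$ converges weakly in $L^2(\prod_v\mu_v)$ to a function $\gamma$, as follows.
\begin{itemize}
\item If $\Delta$ is a square, then $\gamma=1$.
\item If $\Delta$ is not a square and $c_0\ne0$, then $\gamma=1/2$. Indeed, the signs $(t_p,\Delta)_p$ are independent, and at a large inert prime the value $-1$ has probability asymptotic to $1/p$.
\item If $\Delta$ is not a square and $c_0=0$, then $\chi_S$ does not depend on $S$, and its value at a prime $p\notin S$ is $(\frac\Delta p)$. So $\gamma$ is the indicator function of the split classes.
\end{itemize}

For $\phi=\phi_A$, let $\cR_\phi(t,\kappa)$ be the mean of $\prod_{i\in I}\phi(t,\kappa_i)$ over the solutions to $\sum_{i\in I}a_i\kappa_i=\kappa$. As a convolution of bounded functions, it is continuous in $\kappa$. It is positive at $\kappa=0$ whenever $\phi(t,\cdot)$ is not null. This is trivial if $|I|=2$, and is otherwise Roth's theorem for compact abelian groups \cite{CSV}. Hence
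\[
c(\phi):=\int\gamma(t)\cR_\phi(t,0)\d t>0\qquad\text{whenever}\qquad\int\gamma\phi>0.
\]
In (DR), the given set satisfies the latter condition. In (PR), some colour satisfies it. If $I\ne[4]$, then $c_0\ne0$ and every non-null colour satisfies it. We make the following choices for all such $\phi$ simultaneously.

Let $\eps_0$ be small in terms of $r$ and the numbers $c(\phi)$. Write $\bar\phi$ for the average of $\phi$ over the places outside $S$. Take $w_0\ge\eps_0^{-2}$ so large that $\|\phi-\bar\phi\|_1\le\eps_0$ and $\int_{\chi_S=1}\cR_{\bar\phi}(t,0)\d\mu_S\ge c(\phi)/2$. By continuity, there is a neighbourhood $\cV$ of $0\in\cK$ such that
\begin{equation}\label{nbhd}
\int_{\chi_S=1}\cR_{\bar\phi}\Big(t,-\sum_{l\notin I}a_l\kappa_l\Big)\d\mu_S(t)\ge c(\phi)/3\qquad(\kappa_l\in\cV).
\end{equation}

For a large integer $m$, put $\cY=(0,1/m)\times\prod_{p\in S}p^m\Z_p$. If $I\ne[4]$, then $\cY\subseteq\cU_S$. Choose the following independently: $t$ from $\mu_S$; the elements $y_2,y_3,y_4$ uniformly from $\cY$; the point $\bx'$ from $\lambda^S$; and $\boldsymbol\kappa$ from $\lambda_{\cK}$ conditioned on $\kappa_l\in\cV$ for $l\notin I$. Each $\kappa_i$ with $i\in I$ is still uniform on $\cK$. Set
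\[
x_i=t(1+y_i)\quad(i\in I\setminus\{1\}),\qquad x_l=y_l\quad(l\notin I),
\]
and solve $Q(\bx)=0$ for $x_1$ near $t$.

As $m\to\infty$, we have $\bx\to t\be$, and for $i\in I$ the map $t\mapsto x_i$ tends to the identity in $C^1$ on compact subsets of $\cU_S\cap\Q_S^\times$. For large $m$ we may therefore discard an event of probability $\eps_0$, depending only on $t$ and the $y_i$, so that the following hold.
\begin{itemize}
\item We have $\bx\in\cU_S^4$. By Lemma \ref{access}, also $\bx\in\cH_S$ whenever $\chi_S(t)=1$.
\item For $i\in I$, the law of $x_i$ is at most $2\mu_S$, and $\E|\bar\phi(x_i,\kappa_i)-\bar\phi(t,\kappa_i)|\le\eps_0$.
\end{itemize}
The law of $\bx$ is absolutely continuous, since $(x_2,x_3,x_4)$ has a density. By Lemma \ref{local}, replacing $\phi(x_i,x_i',\kappa_i)$ by $\bar\phi(t,\kappa_i)$ for $i\in I$ costs $O(\eps_0)$ in mean. Let $\alpha$ be the mean of $\phi$ over $\cY\times\cU^S\times\cV$ if $I\ne[4]$, and let $\alpha=1$ otherwise. Using \eqref{nbhd} and then Lemma \ref{local} again, we obtain
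\[
\E\,1_{\chi_S(t)=1}\prod_{i\le4}\phi(x_i,x_i',\kappa_i)\ge\frac{c(\phi)}3\alpha^{4-|I|}-O(\eps_0).
\]
If $I=[4]$, this is positive. Otherwise the functions $\phi$ of the $r$ colours sum to $1$, so one of them has $\alpha\ge1/r$. In either case \eqref{positive} follows.
\end{proof}

\section{A sieve estimate}\label{s4}

Fix a smooth real function $\vartheta$ supported on $[-1,1]$, with $\vartheta(0)\ne0$ and $\int_0^1\vartheta'^2=1$. For a fixed number field $F$, let $c_F$ be the residue at $1$ of its Dedekind zeta function with the Euler factors above $p\le w$ removed. The sieve weight of level $R$ is
\[
\nu_F(m)=c_F\log R\,\Big(\sum_{d\mid m,\ (d,W)=1}\mu(d)\,\vartheta\Big(\frac{\log d}{\log R}\Big)\Big)^2.
\]
We need the following variant of \cite[Theorem D.3]{GT10}.

\begin{lemma}\label{sieve}
For $j\le t\le2^{10}$, let $P_j$ be the norm of an affine-linear form in boundedly many variables with integral coefficients in $F_j$. Assume that no $P_j$ vanishes identically modulo a prime $p>w$. Call $p>w$ \emph{bad} if, modulo a prime above $p$, the linear parts of the conjugates of these forms are not all non-zero and pairwise non-proportional. Put $\Xi=\sum_{p\text{ bad}}1/p$. Let $\nu_{F_j}$ have level $R_j=N^{\gamma_j}$, with $0<\gamma_j\le10^{-6}$ fixed. Let $\by$ range over the integer points of a convex body of inradius at least $N^{1/10}$. Then
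\[
\E_{\by}\prod_j\nu_{F_j}(P_j(\by))\ll e^{O(\Xi)}.
\]
If $\Xi=o(1)$, then this average is $1+o(1)$. In that case, for fixed $\beta\in(0,1)$, the points at which $P_1$ has a prime factor in $(w,R_1^\beta]$ contribute $O(\beta)$.
\end{lemma}

\begin{proof}
Expand the squares and count lattice points in residue classes. Even with an additional condition $p_0\mid P_1$, where $p_0\le R_1$, the total error is $O(N^{-1/20})$. Write $e^x\vartheta(x)=\int\tilde\vartheta(u)e^{-iux}\d u$, and put $s_j=(1+iu_j)/\log R_j$ and $s_j'=(1+iu_j')/\log R_j$. The main term is
\[
\prod_j(c_{F_j}\log R_j)\int\prod_{p>w}E_p\,\prod_j\tilde\vartheta(u_j)\tilde\vartheta(u_j')\d u_j\d u_j',
\]
where
\[
E_p=\E_{\by\bmod p}\prod_j\big(1-1_{p\mid P_j}\,p^{-s_j}\big)\big(1-1_{p\mid P_j}\,p^{-s_j'}\big).
\]
The event $p\mid P_j$ always has probability $O(1/p)$. If $p$ is not bad, it has probability $r_j(p)/p+O(p^{-2})$, where $r_j(p)$ is the number of degree one primes of $F_j$ above $p$. Moreover, two such events then occur together with probability $O(p^{-2})$. Writing $\zeta_{j,p}$ for the Euler factor of $\zeta_{F_j}$ at $p$, we obtain
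\[
E_p=\big(1+O(p^{-2}+1_{p\text{ bad}}/p)\big)\prod_j\frac{\zeta_{j,p}(1+s_j+s_j')}{\zeta_{j,p}(1+s_j)\,\zeta_{j,p}(1+s_j')}.
\]
The Euler product is $(\log N)^{O(1)}$ and $\tilde\vartheta$ decays rapidly, so we may restrict to $|u_j|,|u_j'|\le\sqrt{\log N}$. In this range, the product over $p>w$ of the $j$th quotient is $(1+o(1))c_{F_j}^{-1}s_js_j'/(s_j+s_j')$. The first two assertions now follow from the identity
\[
\iint\tilde\vartheta(u)\tilde\vartheta(u')\frac{(1+iu)(1+iu')}{2+iu+iu'}\d u\d u'=\int_0^\infty\vartheta'^2=1.
\]
Imposing $p_0\mid P_1$ replaces $E_{p_0}$ by a quantity of size
\[
O\Big(\frac{|1-p_0^{-s_1}|}{p_0}\Big)=O\Big(\frac{(1+|u_1|)\log p_0}{p_0\log R_1}\Big).
\]
Summing over $p_0\le R_1^\beta$ gives the last assertion.
\end{proof}

From now on $R=N^{10^{-6}}$, and $\nu=\nu_\Q$ has level $R$. Note that
\begin{equation}\label{major}
\Lambda(x)+\Lambda_w(x)\ll\Lambda_w(x)\,(1+\nu(x-c_0)).
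\end{equation}

\section{The weight function}\label{s5}

Assume \eqref{positive}. Then there is a point $m\,z_S\cdot\be\in\cH_S\cap\cU_S^4$ such that every neighbourhood of it makes a positive contribution to the integral. After rescaling $z_S$ by an $S$-unit and adjusting $m$, we may assume that its finite components lie in $\cO\otimes\Z_p$. Let $q_0$ be a high power of $\prod_{p\in S}p$, and let $\cZ\subset\cO$ be the class modulo $q_0$ determined by these components. Put
\[
\bx(z)=m\,z\cdot\be.
\]
For $z\in\cZ$, this is an integer zero of $Q$ that lies in $\cU_p^4$ for each prime $p\in S$.

\subsection{Random multipliers}
Fix small numbers $\rho,\beta>0$ and $0<\eta\le10^{-4}$. Let $\cB$ be a fixed ball about the origin in $L\otimes\R$, and set
\[
B=e^{\sqrt{\log N}},\qquad Y=(\log N)^{1/4},\qquad k=\lceil100\log\log N\rceil.
\]
If $n=1$, put $k'=0$. If $n=2$, let $k'$ be the largest integer with $2^{k'}\le\eta\log N$. Let $b_j=B$ for $j\le k$, and let $b_{k+j}=B(e^{2^j},1)\in(L_1\times L_2)\otimes\R$ for $j\le k'$.

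For $j\le k+k'$, independently choose $\zeta_j$ uniformly from the elements of
\[
(1+q_0\cO)\cap b_j(1+\rho^2j^{-2}\cB)
\]
whose norm has no prime factor up to $Y$, and choose $\tau_j$ uniformly from $\{1,\sigma_1,\sigma_2,\sigma_1\sigma_2\}$. Put
\[
\zeta=\prod_{j\le k}\tau_j\zeta_j,\qquad\xi=\prod_{j>k}\tau_j\zeta_j,\qquad D=\Nm(\zeta\xi)\le N^{5\eta}.
\]
The factor $\zeta$ supplies the rotations. The factor $\xi$ is needed only in Lemma \ref{dominate}.

The conditions on $\zeta_j$ have period $B^{o(1)}$. Hence its residues modulo the primes $p\le Y$ outside $S$ are independent and uniform on the units, up to an error $O(B^{-1/2})$ in total variation. Moreover, for $p\notin S$, a polynomial of bounded degree that is non-zero modulo $p$ vanishes modulo $p$ at $\zeta_j$ with probability
\begin{equation}\label{SZ}
O(1/p+B^{-1/2}).
\end{equation}
Define $\pi_p=1/p$ for $p\le Y$, and $\pi_p=k/\min(p,B^{1/2})$ for $p>Y$. Then $\P(p\mid D)\ll\pi_p$. If a random integer $1\le d\le N$ satisfies $\P(p\mid d)\ll\pi_p$ for all $p$, then
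\begin{equation}\label{pisum}
\E\sum_{p\mid d,\ p>y}\pi_p\ll1/y+k^2/Y,
\end{equation}
where we use that $d$ has $O(\log N)$ prime factors exceeding $B^{1/2}$.

Call $D$ \emph{regular} if it is squarefree and $\sum_{p\mid D}\pi_p\le Y^{-1/2}$. This has probability $1-o(1)$. For the second condition, apply \eqref{pisum} with $y=Y$. For the first, recall that in a number field of degree $d$, an ideal $\mathfrak a$ has $O(X^d/\Nm\mathfrak a)$ non-zero elements of size at most $X$. Therefore $\P(\zeta_j\in\mathfrak a)\ll k^{O(1)}/\Nm\mathfrak a$. It follows that $\P(p^2\mid D)\ll k^{O(1)}/p^2$, and we sum this over $p>Y$.

\subsection{The counting operator}
Given the multipliers, choose $z$ uniformly from
\begin{equation}\label{region}
\cZ\cap\sqrt N\,B^{-k}\xi^{-1}z_\infty(1+\rho\cB),
\end{equation}
where $z_\infty$ is the real component of $z_S$. This set has $\asymp N^2/D$ elements, and does not depend on $\tau_1,\ldots,\tau_k$. Define
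\[
V(z)=\prod_{i\le n}\log R\,\Big(\sum_{d\mid\Nm_iz,\ (d,q_0)=1}\mu(d)\,\vartheta\Big(\frac{\log d}{\log R}\Big)\Big)^2
\]
if $\Nm z$ has no prime factor $p\le R^\beta$ outside $S$, and $V(z)=0$ otherwise. Thus $V\ll(\log N)^n$. For real functions supported on $[N]$, put
\[
T(f_1,\ldots,f_4)=\E\,1_{D\text{ regular}}\,V(z)\prod_{i\le4}f_i(x_i),\qquad\bx=\bx(\zeta\xi z).
\]
It is important that $T$ does not depend on $w$.

Let $\lambda_S'$ be the limiting law of $(\bx/N,(\bx)_{p\in S})$. If $\rho$ is small, then $\lambda'_S$ is absolutely continuous with respect to $\lambda_S$, and its density is positive near $m\,z_S\cdot\be$. Hence $\lambda=\lambda_S'\times\lambda^S\times\lambda_{\cK}$ satisfies
\begin{equation}\label{positive2}
\int\phi_A^{\otimes4}\d\lambda>0.
\end{equation}
The measure $\lambda$ does not depend on $\beta$.

In Lemma \ref{det} we shall specify a $w$-smooth multiple $M=M(w)$ of $W_0$. Call $f$ \emph{negligible} if, for every $b=b_N\in[M]$, the function $\frac{\varphi(W)}Wf(M\,\cdot\,+b)$ on $[N/M]$ is orthogonal to all nilsequences.

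\begin{prop}\label{control}
Suppose that $|f_i|\ll\Lambda+\Lambda_w$ for all $i$, and that some $f_i$ is negligible. Then $T(f_1,\ldots,f_4)=o(1)$.
\end{prop}

\begin{prop}\label{structured}
If $\psi_1,\ldots,\psi_4$ are nilsequences with values in $[0,1]$, then
\[
\lim T(\psi_1\Lambda,\ldots,\psi_4\Lambda)=c\int\phi_{\psi_1}\otimes\cdots\otimes\phi_{\psi_4}\d\lambda+O(\beta).
\]
Here $c>0$ and the implied constant are independent of $\beta$ and the $\psi_i$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{transfer} given Propositions \ref{control} and \ref{structured}]
Let $g$ be bounded and orthogonal in $L^2(\mathsf P)$ to all nilsequences. Indicator functions of fixed residue classes are nilsequences. There are countably many nilmanifolds, each with a separable space of continuous functions. A diagonal argument therefore shows that $g\Lambda$ is negligible if $w$ grows slowly enough.

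Let $\mathsf T$ be the Loeb measure on quadruples given by the weights in $T(\Lambda,\Lambda,\Lambda,\Lambda)$. It is finite by Proposition \ref{structured}. By Proposition \ref{control}, a product of four bounded functions, one of which is $g$, has $\mathsf T$-integral zero. Taking $g$ to be the indicator function of a sequence of sets of $\mathsf P$-measure $o(1)$, we see that the marginals of $\mathsf T$ are absolutely continuous with respect to $\mathsf P$.

We may therefore replace $1_A$ in $\int1_A^{\otimes4}\d\mathsf T$ by its conditional expectation on the $\sigma$-algebra generated by nilsequences. This conditional expectation is an $L^1(\mathsf P)$ limit of nilsequences $\psi$ with values in $[0,1]$, and $\phi_\psi\to\phi_A$ in $L^1$. The marginals of $\lambda$ are also absolutely continuous, by Lemma \ref{local}. Passing to the limit in Proposition \ref{structured} gives
\[
\lim T(1_A\Lambda,\ldots,1_A\Lambda)=c\int\phi_A^{\otimes4}\d\lambda+O(\beta).
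\]
By \eqref{positive2}, this is positive when $\beta$ is small.

For $i\ne j$, the polynomial $x_i-x_j$ in $z$ is non-zero, so solutions with a repeated coordinate contribute $O(N^{-1/4})$. Given the multipliers, $\bx$ determines $\Nm z$, and so arises from $N^{o(1)}$ elements of \eqref{region}. Each solution thus has weight at most $N^{-2+5\eta+o(1)}$. Taking $\eta<\eps/6$ completes the proof.
\end{proof}

\section{A generalised von Neumann theorem}\label{s6}

In this section we prove Proposition \ref{control}. Implied constants may depend on all the fixed parameters of \S\ref{s5}, and expectations are restricted to regular $D$.

\subsection{Reduction to linear forms}
For $i\le k$, write $\tau_i=\sigma_1^{\epsilon_{2,i}}\sigma_2^{\epsilon_{1,i}}$. The vectors $\epsilon_1,\epsilon_2\in\{0,1\}^k$ are independent, and $u_j(\zeta)$ depends on $\epsilon_j$ but not on the other vector. Hence
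\[
T=\E\,VG_1G_2,\qquad G_1=\E_{\epsilon_1}f_1(x_1)f_2(x_2),\qquad G_2=\E_{\epsilon_2}f_3(x_3)f_4(x_4).
\]
By Cauchy--Schwarz, it suffices to prove that $\E VG_j^2\ll1$, and that $\E VG_j^2=o(1)$ if $G_j$ involves a negligible function.

Fix $j$. Let $v\in\Z^2\subset K_j$ be the $j$th component of $\bx(z)$. The $j$th component of $\bx(\zeta\xi z)$ is then $\alpha v$, where $\alpha=u_j(\zeta\xi)$ has norm $D$. Let $U(v)$ be the indicator function, normalised to have mean one, of the event that $\Nm v$ has no prime factor $p\le w$ outside $S$. Let $\nu_*(v)=\prod_i\nu_{F_i}(\Nm_iv)$, with level $R^\beta$, where the $F_i$ are the field components of $K_j$.

\begin{lemma}\label{dominate}
We have
\[
\E\,VG_j^2\ll\E\,\frac D{N^2}\sum_{v\in\Z^2}U(v)\nu_*(v)G_j(v)^2.
\]
\end{lemma}

\begin{proof}
Condition on the $\zeta_i$, and on the cosets $\tau_i\langle\sigma_j\rangle$ for $i>k$. This determines $u_j(\xi)$, so $G_j$ becomes a function of $v$. There remain $2^{k'}$ equally likely choices for $\xi$.

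Suppose that $v$ arises from some $z$ with $V(z)\ne0$. Then $U(v)\nu_*(v)\gg\log N$ if $K_j$ is a field, and $U(v)\nu_*(v)\gg(\log N)^2$ if $K_j$ is split. The vector $v$ determines $\Nm z$, which has $O(1)$ prime factors counted with multiplicity. So there are $O(1)$ possibilities for the ideal generated by $z$. For each $\xi$, such an ideal has $O(1)$ generators in \eqref{region}, because the ratio of two of them is a unit lying in a fixed compact set. Since $V\ll(\log N)^n$, this proves the lemma when $n=1$ or $K_j$ is split.

In the remaining case, $\sigma_j$ interchanges $L_1$ and $L_2$. The values of $\log(\Nm_1\xi/\Nm_2\xi)$ are then within $O(1)$ of the $2^{k'}$ distinct integers $2\sum_{i\le k'}\pm2^i$. The ideal generated by $z$ determines $\Nm_1z/\Nm_2z$, so by \eqref{region} it is compatible with only $O(1)$ choices of $\xi$. This saves a factor $2^{k'}\asymp\log N$, as required.
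\end{proof}

The rest of the argument is the same for either $j$ and for either function in $G_j$. We take $j=1$, and let $f_1$ be the function that may be negligible. Write $\alpha=s+t\sqrt{d_1}$ and $v=(y_1,y_2)$. The coordinates of $\alpha v$ are
\[
\ell_1(v)=sy_1-a_2ty_2,\qquad\ell_2(v)=a_1ty_1+sy_2.
\]
These forms are primitive, since $D$ is squarefree and $s\equiv1\pmod{q_0}$. Let $\alpha'$, $\ell_3$ and $\ell_4$ be defined in the same way from an independent copy $\epsilon_1'$ of $\epsilon_1$. Expanding the square in Lemma \ref{dominate} gives $\E\Sigma$, where
\[
\Sigma=\frac D{N^2}\sum_vU(v)\nu_*(v)\,f_1(\ell_1v)f_2(\ell_2v)f_1(\ell_3v)f_2(\ell_4v).
\]
The sum is supported on a parallelogram of area $\asymp N^2/D$ and inradius at least $N^{1/2}$.

\subsection{The determinants}
Write $\alpha'\bar\alpha=s''+t''\sqrt{d_1}$, so that $|s''|\asymp D$ and $t''\ll D$. Up to sign, the determinant of any two of the $\ell_i$ is $D$, $s''$, $a_1t''$ or $a_2t''$. Put
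\[
\fd=|a_1a_2Ds''t''|,\qquad\fS=\exp\Big(C\sum_{p\mid\fd}\frac1p\Big),
\]
where $C$ is a large constant. If $\fd\ne0$, let $q\le N^{1/100}$ be the largest divisor of $\fd$ coprime to $W$.

\begin{lemma}\label{det}
We have
\[
\P(\fd=0)\ll2^{-k},\qquad\P(p\mid\fd,\ \fd\ne0)\ll\pi_p,\qquad\E\,1_{\fd\ne0}\fS^2\ll1.
\]
There is a $w$-smooth integer $M=M(w)$ such that the limiting probability of the event
\begin{equation}\label{good}
|t''|\ge D/C_0,\qquad W_0\fd\mid Mq,\qquad\sum_{p\mid q}\pi_p\le w^{-1/2}
\end{equation}
tends to one as the fixed number $C_0$ tends to infinity.
\end{lemma}

\begin{proof}
With probability $1-2^{-k}$, the vectors $\epsilon_1$ and $\epsilon_1'$ differ. Let $i$ be the first place at which they do. Condition on everything except $\zeta_i$. Then $\alpha'\bar\alpha=\alpha_0u^2$, where $u$ is $u_1(\zeta_i)$ or its conjugate. The element $\alpha_0$ is invertible at every prime that divides none of the other $\Nm\zeta_{i'}$.

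At such a prime $p\notin S$, the map $u_1$ is dominant over $\overline{\F}_p$. So $s''t''$ is a polynomial in $\zeta_i$ that is non-zero modulo $p$. The first two bounds follow from \eqref{SZ} and $\P(p\mid D)\ll\pi_p$. Primes exceeding $Y$ contribute $O(1)$ to $\sum_{p\mid\fd}1/p$, since $\fd\le N$. Given the conjugations, the events $p\mid\fd$ with $p\le Y$ are independent, up to an error $O(kB^{-1/2})$. The third bound follows.

For a fixed prime $p$, the polynomial $s''t''$ lies in a fixed compact family of non-zero polynomials over $\Z_p$. The limiting probability that $p^e\mid\fd$ therefore tends to zero as $e\to\infty$. So we can choose $M$ such that the second condition in \eqref{good} has probability $1-o(1)$. The third has probability $1-o(1)$ by \eqref{pisum}.

Finally, $i\le J$ with probability $1-2^{-J}$. For fixed $i$, the ratio $u/\bar u$ has a non-atomic limiting distribution on the real norm one curve. The first condition fails only when $\alpha'/\alpha$ is within $O(1/C_0)$ of $\pm1$, so its probability is as claimed.
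\end{proof}

We always have $\Sigma\ll(\log N)^4$, so the case $\fd=0$ contributes $o(1)$. Assume that $\fd\ne0$. Split $v$ into classes $v_0$ modulo $W_0$, to obtain
\[
\Sigma=\E_{v_0}\,l(v_0)\Sigma(v_0),\qquad l(v_0)=U(v_0)\prod_{i\le4}\Lambda_w(\ell_iv_0),
\]
where
\[
\Sigma(v_0)=\frac{DW_0^2}{N^2}\sum_{v\equiv v_0}\nu_*(v)\prod_{i\le4}g_i(\ell_iv).
\]
Here $g_1=g_3$ and $g_2=g_4$ are $\varphi(W)/W_0$ times $f_1$ and $f_2$ respectively. By \eqref{major}, we have $|g_i|\ll\nu'$, where $\nu'(x)=1+\nu(x-c_0)$.

A primitive vector $\mathbf k_i$ in the kernel of $\ell_i$ has norm equal to $D$ times an $S$-unit. So if $p\notin S$ and $p\nmid\fd$, then the $\ell_i$ and the two linear factors of $\Nm v$ are pairwise non-proportional modulo $p$. Such a prime contributes a factor $1+O(p^{-2})$ to $\E_{v_0}l(v_0)$. Any other prime outside $S$ contributes at most $1+O(1/p)$. Together with Lemma \ref{sieve}, this gives
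\begin{equation}\label{crude}
\E_{v_0}l(v_0)\ll\fS,\qquad\Sigma\ll\fS,\qquad l(v_0)\ll(\log w)^6.
\end{equation}
By Lemma \ref{det}, we conclude that $\E VG_1^2\ll1$. By Cauchy--Schwarz, the contribution to $\E\Sigma$ from the complement of \eqref{good} tends to zero as $C_0\to\infty$. We now fix $C_0$ and assume \eqref{good}.

\subsection{Gowers norms on progressions}
We use the standard weighted Cauchy--Schwarz inequality in the following form. Let $y,h_1,\ldots,h_r$ be independent random variables, and let $F$ be a function of them. Suppose that $F_i$ and $\nu_i$ do not depend on $h_i$, and that $\max(1,|F_i|)\le\nu_i$. Then
\begin{equation}\label{CS}
\Big|\E F\prod_iF_i\Big|^{2^r}\le(\E\cW)^{2^r-1}\,\E\,\cW\prod_{\omega\in\{0,1\}^r}F(y,h^\omega),\qquad\cW=\prod_i\prod_{\omega:\,\omega_i=0}\nu_i(y,h^\omega),
\end{equation}
where $h^\omega$ selects from two independent copies of each $h_i$. To prove this, duplicate $h_1,\ldots,h_r$ in turn. At the $i$th step, use the product of the copies of $\nu_i$ as the weight; its mean is at most $\E\cW$.

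For $b\in[M]$, put $g^{(b)}=g_1(M\,\cdot\,+b)$.

\begin{lemma}\label{vN}
If \eqref{good} holds, then
\[
|\Sigma(v_0)|^8\ll\E_{b\in[M],\ b\equiv\ell_1v_0\bmod W_0}\|g^{(b)}\|_{U^3(q)}^8+o(1).
\]
\end{lemma}

\begin{proof}
Put $\bw_1=Mq\,\mathbf k_1/D$, and $\bw_i=Mq\,\mathbf k_i/\ell_1(\mathbf k_i)$ for $i\ge2$. By \eqref{good}, these vectors lie in $W_0\Z^2$, and $|\ell_j(\bw_i)|\asymp Mq$ for $i\ne j$. In $\Sigma(v_0)$, replace $v$ by $v+\sum h_i\bw_i$, and average over $h_i\in[N/(Mq)]$. The new variable $v$ may be restricted to a bounded dilate of the original parallelogram. Thus $\Sigma(v_0)$ is a bounded multiple of an average over independent variables $v,h_1,\ldots,h_4$, in which the factor $g_i$ does not involve $h_i$.

In the applications of Lemma \ref{sieve} below, every bad prime divides $q$, so $\Xi=o(1)$. Indeed, modulo any other prime $p>w$, a copy of $\ell_i$ involves exactly the three shifts with index other than $i$. A linear factor of a copy of $\Nm v$ involves all four shifts. Two of our forms therefore involve different sets of shifts, unless they are the two factors of the same norm, and these are independent in $v$.

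Apply \eqref{CS} with $r=4$, $F=\nu_*-1$ and weights $\nu'$. Expanding the product and using Lemma \ref{sieve}, we find that the right-hand side is $o(1)$. We may therefore delete $\nu_*$.

Next apply \eqref{CS} to the variables $h_2,h_3,h_4$, with $y=(v,h_1)$ and $F=g_1$. This bounds the eighth power of our average by a constant times $\E\,\cW\Pi$, where
\[
\Pi=\prod_{\omega}g_1\big(\ell_1v+Mq(h_2^{\omega_2}+h_3^{\omega_3}+h_4^{\omega_4})\big)
\]
does not involve $h_1$, and $\cW$ is a product of twelve values of $\nu'$. Let $\Pi'$ be $\Pi$ with $\nu'$ in place of $g_1$. Lemma \ref{sieve} gives
\[
\E\,\Pi'\ll1,\qquad\E\,\Pi'\,(\E_{h_1}\cW-2^{12})^2=o(1).
\]
Hence $\E\,\cW\Pi=2^{12}\E\Pi+o(1)$.

For each $v$, the average of $\Pi$ over the shifts is a power of a box norm, and so is non-negative. Since $\ell_1$ is primitive, $\ell_1v$ takes each value with probability $O(W_0/N)$. We may therefore bound $\E\Pi$ by a constant times the corresponding average with $\ell_1v$ uniform on its class modulo $W_0$ in an interval of length $O(N)$. Split this class modulo $Mq$. The differences $h_i^1-h_i^0$ carry Fej\'er weights, which are removed by Fourier expansion and the Gowers--Cauchy--Schwarz inequality. This gives the stated bound.
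\end{proof}

\subsection{Concatenation}
Call $q\le N^{1/100}$ \emph{admissible} if $(q,W)=1$ and $\sum_{p\mid q}\pi_p\le w^{-1/2}$. Fix $b=b_N$, and put $g=g^{(b)}$ and $\nu_b=\nu(M\,\cdot\,+b-c_0)$. By Lemma \ref{sieve},
\begin{equation}\label{nub}
\|\nu_b-1\|_{U^d(qq')}=o(1)\qquad(d\le6)
\end{equation}
for all admissible $q$ and $q'$. In particular, $\|g\|_{U^3(q)}\ll1$.

\begin{lemma}\label{concat}
Suppose that $f_1$ is negligible. For each fixed $\gamma>0$ there is $J=J(\gamma)$, independent of $b$, such that there are no $J$ pairwise coprime admissible integers $q$ with $\|g\|_{U^3(q)}\ge\gamma$.
\end{lemma}

\begin{proof}
Suppose that $q_1,\ldots,q_J$ are such integers. By \eqref{nub}, the classes modulo $q_i$ on which $\nu_b-1$ does not have $U^6$ norm $o(1)$ contribute $o(1)$ to $\|g\|_{U^3(q_i)}^8$. On the other classes, $g$ has bounded $U^3$ norm. So (B) applies, with parameter $\gamma/2$, on a proportion $\gg_\gamma1$ of the classes. We obtain a real $1$-bounded function $\Phi_i$ with
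\[
\E\,g\Phi_i\ge c(\gamma)>0,
\]
whose restriction to each class modulo $q_i$ is a nilsequence of degree two and complexity $O_\gamma(1)$.

Let $\gamma'$ be small in terms of $\gamma$. Let $\eps$ be small, and $J$ large, in terms of both. Put $\Phi=\E_i\Phi_i$. Project $\Phi$ onto the closed span of the nilsequences in the Loeb space of $[N/M]$, and approximate the projection in $L^2$ by a real $1$-bounded nilsequence $\psi$. By (A), we can arrange that $\Phi'=\Phi-\psi$ satisfies
\[
\|\Phi'\|_{U^5}\le\eps,\qquad|\E\,\Phi'\psi|\le\eps.
\]
If $|\E\,\Phi'\Phi_i|\ge\gamma'$, then $\|\Phi'\|_{U^3(q_i)}\gg_{\gamma,\gamma'}1$, by the converse part of (A). By (C), this happens for only $O_{\gamma,\gamma'}(1)$ indices $i$. Consequently
\[
\E\,\Phi'^2\le\E_i|\E\,\Phi'\Phi_i|+\eps\le3\gamma'.
\]
Each of $\Phi_i\Phi_j$, $\Phi_i\psi$ and $\psi^2$ is a nilsequence of bounded complexity on every class modulo $q_iq_j$. Hence $\E(\nu_b-1)\Phi'^2=o(1)$, by \eqref{nub} and (A). Since $g$ is orthogonal to $\psi$, we obtain
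\[
c(\gamma)\le\E\,g\Phi'+o(1)\ll\big(\E(1+\nu_b)\Phi'^2\big)^{1/2}+o(1)\ll\gamma'^{1/2}.
\]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{control}]
For each $b$, take a maximal pairwise coprime family of admissible integers at which the norm of $g^{(b)}$ is at least $\gamma$. By Lemma \ref{concat}, it has fewer than $J$ members. Every admissible $q$ with $\|g^{(b)}\|_{U^3(q)}\ge\gamma$ shares a prime factor with one of them. By Lemma \ref{det} and the definition of admissibility,
\[
\P\big(\eqref{good}\text{ holds and }\|g^{(b)}\|_{U^3(q)}\ge\gamma\big)\ll Jw^{-1/2},
\]
uniformly in $b$. Combine this with Lemma \ref{vN} and \eqref{crude}, noting that $\ell_1v_0$ is uniformly distributed modulo $W_0$. The contribution to $\E\Sigma$ from the event \eqref{good} is then
\[
\ll\gamma+(\log w)^6(Jw^{-1/2})^{1/8}+o(1)=\gamma+o(1).
\]
Letting $\gamma\to0$ and then $C_0\to\infty$ gives $\E VG_1^2=o(1)$.
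\end{proof}

\section{Nilsequences on the cone}\label{s7}

It remains to prove Proposition \ref{structured}. Here $\bx=\bx(\zeta\xi z)$, and `almost every' refers to the Loeb measure on the multipliers. Take coordinates for $z$ from integral bases of the fields $L_i$. The region in \eqref{region} is then a convex set of positive relative volume in a box centred at the origin. The sides of this box tend to infinity, and its image under multiplication by $\zeta\xi$ contains a ball of radius $\gg\sqrt N$ about the origin.

\subsection{Polynomial phases}

\begin{lemma}\label{weyl}
Let $p_1,\ldots,p_4$ be real polynomials of degree at most four. Suppose that there is no $\theta$ for which every $p_i(x)-\theta a_ix^2$ is major on $[N]$. Then, for almost every choice of multipliers, $\sum_ip_i(x_i)$ is not major as a polynomial in $z$.
\end{lemma}

\begin{proof}
Discard constant terms. Subtracting a multiple of $Q$, we may assume that $P=\sum p_i(x_i)$ has no term in $x_4^2$. A diagonal form is divisible by $Q$ only if it is a scalar multiple of $Q$. Moreover, the image of $z\mapsto\bx(z)$ is Zariski dense in the irreducible cone $Q=0$. So $P\mapsto P\circ\bx$ is injective on the space of such $P$. It is a fixed graded rational linear map, and so has a graded rational left inverse.

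Suppose that $P(\bx(\zeta\xi z))$ is major. Substitute $z'=\zeta\xi z$, noting that $D/(\zeta\xi)\in\cO$, and apply the left inverse. We find that the coefficient of $x_i^j$ in $P$ is within $O(N^{-j})$ of a rational number whose denominator divides $O(1)\cdot D^8$.

Suppose that this happens for two coprime values of $D$. Since $D^{16}\le N^{1/2}$, the two rational approximations coincide. Their denominators are then bounded, so every $p_i$ is major, contrary to hypothesis. Hence, if some regular $D_0$ is exceptional, then every exceptional $D$ shares a prime factor with $D_0$. This event has probability $\ll\sum_{p\mid D_0}\pi_p=o(1)$.
\end{proof}

\subsection{The structured count}
Let $V_w(z)$ be the indicator function, normalised to have mean one, of the event that $\Nm z$ has no prime factor $p\le w$ outside $S$. Multiplication by $\zeta\xi$ preserves Haar measure on $(\cO\otimes\Z_p)^\times$ for $p\le w$. Therefore, under the weight
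\[
\mathbf V(z)=V_w(z)\prod_{i\le4}\Lambda_w(x_i),
\]
the point $\bx$ has independent laws $\lambda_p$ at the primes $p\le w$ outside $S$. By Lemma \ref{local}, the limiting mean $c_w$ of this weight converges to a positive number as $w\to\infty$.

\begin{lemma}\label{nil}
Let $\psi_1,\ldots,\psi_4$ be nilsequences. Then, with $w$ fixed in the inner limit,
\[
\lim_{w\to\infty}\ \lim\ c_w^{-1}\,\E\,\mathbf V(z)\prod_i\psi_i(x_i)=\int\phi_{\psi_1}\otimes\cdots\otimes\phi_{\psi_4}\d\lambda.
\]
\end{lemma}

\begin{proof}
Apply the factorisation in (E) to the four nilsequences together, and pass to a lattice of finite index. Up to $o(1)$, each $\psi_i(x)$ becomes a continuous function of $x/N$, of the class of $x$ to a fixed modulus, and of $g(x)\Gamma$, where $g$ is totally equidistributed in $G/\Gamma$. By linearity and uniform approximation, we may assume that $\psi_i$ is a function of the first two arguments times $F_i(g(x)\Gamma)$. We may also assume that each $F_i$ either has mean zero on every orbit of $[G,G]$, or is a horizontal character.

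Suppose first that some $F_i$ is of the former kind. We show that both sides vanish. By Lemma \ref{weyl} and (E), for almost every choice of multipliers, any three of the four sequences $g(x_j)$ are jointly totally equidistributed as $z$ varies. Indeed, if one of the polynomials $p_j$ in that lemma is zero, then the excluded alternative forces all four to be major.

Now factorise $(g(x_1),\ldots,g(x_4))$ by (E), and let $G'\le G^4$ be the resulting subgroup. It projects onto any three coordinates. For $y,y'\in G$, it therefore contains elements of the shapes $(y,1,1,*)$ and $(y',1,*,1)$, whose commutator is $([y,y'],1,1,1)$. By symmetry, $G'$ contains the normal subgroup $[G,G]^4$. The limiting distribution on each residue class in each sub-box is thus invariant under $[G,G]^4$, and the left-hand side vanishes.

Similarly, for $\theta\in\Theta$, the subgroup of $G\times\R$ attached to $(g(x),\theta x^2)$ projects onto $G$, and so contains $[G,G]\times\{0\}$. Together with \eqref{primes}, this shows that $\psi_i$ is orthogonal in $L^2(\mathsf P)$ to every continuous function of $\iota$. Hence $\phi_{\psi_i}=0$.

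Now suppose that $F_i(g(x)\Gamma)=e(p_i(x))$ for all $i$. If some $p_i$ is not the sum of a major polynomial and a multiple of $x^2$, then both sides again vanish, by Lemma \ref{weyl}, (E) and \eqref{primes}. Otherwise we may absorb the major parts into the first factor, and assume that $p_i(x)=\theta_ix^2$ with $\theta_i\in\Theta$. In this case $\psi_i$ is a continuous function of $\iota$.

If there is no $\theta\in\Theta$ with $\theta_i=a_i\theta$ for all $i$, then the left-hand side vanishes by Lemma \ref{weyl}, and the right-hand side vanishes by the definition of $\lambda_{\cK}$. If there is such a $\theta$, then the product of the phases is $1$ on both sides. What remains is a continuous function of $\bx/N$ and of $\bx$ to a fixed modulus. For such a function, the identity follows from the description of the local laws above.
\end{proof}

\begin{proof}[Proof of Proposition \ref{structured}]
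By \eqref{primes} and (A), each $\psi_i(\Lambda-\Lambda_w)1_{[N]}$ is negligible. Proposition \ref{control} therefore allows us to replace every $\Lambda$ by $\Lambda_w$.

Put $\nu_L(z)=\prod_{i\le n}\nu_{L_i}(\Nm_iz)$, with level $R$. By the definition of the constants $c_{L_i}$, there is a number $c'>0$, depending only on $L$ and $S$, such that
\[
V(z)=c'\,V_w(z)\,\nu_L(z)\,1_{\Nm z\text{ has no prime factor in }(w,R^\beta]}.
\]
Fix the multipliers, and fix the class of $z$ modulo $W_1=q_0W_0$. By Lemma \ref{sieve}, removing the last factor changes the mean over this class by $O(\beta)\mathbf V$.

Next apply Lemma \ref{sieve} to the forms $\Nm_i(z+W_1(h_0+\omega\cdot\mathbf h))$, where $\omega\in\{0,1\}^9$. This shows that the function $h\mapsto\nu_L(z+W_1h)-1$ on $[N^{1/5}]$ has $U^9$ norm $o(1)$ on average over $z$. Along each such line, $\prod_i\psi_i(x_i)$ is a nilsequence of degree at most eight and bounded complexity. The boundary of the region contributes $o(1)$, by the divisor bound. By (A), we may therefore replace $\nu_L$ by $1$.

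The mean of $\mathbf V$ is $O(1)$ for each choice of multipliers, and $D$ is regular with probability $1-o(1)$. Summing over the classes gives
\[
T(\psi_1\Lambda,\ldots,\psi_4\Lambda)=c'\,\E\,\mathbf V(z)\prod_i\psi_i(x_i)+O(\beta)+o(1).
\]
If $w$ grows sufficiently slowly, the proposition now follows from Lemma \ref{nil}, with $c=c'\lim_{w\to\infty}c_w$.
\end{proof}

\end{document}
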